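\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corr}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\SS{\mathbb S}
\def\pt{\partial}
\def\eps{\varepsilon}
\def\D{\mathcal D}
\def\M{\mathcal M}
\def\V{\mathsf V}

\begin{document}
\title[Contraction by anisotropic mean curvature]{Convex hypersurfaces contracting by anisotropic mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the singularity of a closed convex hypersurface moving by its anisotropic mean curvature. For every smooth strictly convex Wulff shape in $\R^3$, we prove that every strictly convex surface contracts to a point, and that near the final time $T$ both principal curvatures are comparable to $(T-t)^{-1/2}$, with constants independent of the initial surface. In all dimensions, if the Wulff shape is close to an ellipsoid, then every strictly convex hypersurface converges to it smoothly after rescaling. This extends Huisken's theorem to an open set of anisotropies. The closeness assumption cannot be dropped: in each $\R^{n+1}$, $n\geq2$, there is a smooth norm with solutions that start arbitrarily near the Wulff shape and do not converge to it. The proofs rest on a noncollapsing estimate valid for all anisotropies and on a second order analysis of the flow near cylinders.
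\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By an \emph{anisotropy} we mean a positive function $F\in C^\infty(\SS^n)$ such that $\nabla^2F+Fg_{\SS^n}$ is positive definite. We do not assume that $F$ is even. Such a function is the support function of a smooth strictly convex body $W_F\subset\R^{n+1}$, the Wulff shape, which minimizes the energy $\int F(\nu)d\mu$ among sets of the same volume. Extend $F$ to be homogeneous of degree one. A hypersurface with outward unit normal $\nu$ then has the anisotropic normal $\nu_F=DF(\nu)\in\Sigma_F:=\pt W_F$ and the anisotropic mean curvature $H_F=\operatorname{tr}d\nu_F$.

Several curvature flows are known to deform convex hypersurfaces into the Wulff shape: the volume preserving flows of Andrews \cite{And01} and Andrews--Lei--Wei--Xiong \cite{ALWX}, the inverse flow of Xia \cite{Xia17}, and the locally constrained flows of Wei and Xiong \cite{WX}. Each of them improves an isoperimetric ratio. Much less is known about the flow on which they are modelled, the anisotropic mean curvature flow
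\begin{equation}\label{flow-F}
\frac{\pt}{\pt t}X=-H_F\,\nu_F .
\end{equation}
We also allow a second anisotropy $N$, the mobility, and consider
\begin{equation}\label{flow}
\frac{\pt}{\pt t}X=-H_F\,\nu_N .
\end{equation}
The inward normal speed is $N(\nu)H_F$. The choice $N=F$ gives \eqref{flow-F}, and $N\equiv1$ gives the $L^2$ gradient flow of the energy.

For $F=N\equiv1$ and $n\geq 2$, Huisken \cite{Hui84} proved that convex hypersurfaces contract to round points. For $n=1$ the anisotropic counterpart is due to Gage and Li \cite{GL94}; see also \cite{CZ99}. For $n\ge2$, convexity is known to be preserved by \eqref{flow-F}, even for nonsmooth norms \cite{BCCN,CC06}. To our knowledge, however, the shape of a general convex solution at its singular time has not been determined for any Wulff shape other than an ellipsoid. The usual tools are missing. The anisotropy adds terms of critical order to the evolution of the second fundamental form, so Huisken's pinching argument does not apply, and no analogue of his monotonicity formula is available.

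Degeneration is a real possibility. If $W_F=[-1,1]^3$, a box with half-sides $(a,a,l)$ evolves under the crystalline version of \eqref{flow-F} by $a'=-1/a-1/l$, $l'=-2/a$. It collapses to a segment whenever $l>2a$ initially. Our main result shows that no degeneration occurs for a smooth anisotropy in $\R^3$.

\begin{thm}\label{thm1}
Let $n=2$ and let $F,N$ be any anisotropies. There is a constant $C=C(F,N)$ with the following property. The solution $M_t=\pt K_t$ of \eqref{flow} starting from any smooth, closed and strictly convex surface contracts to a point $x_*$ at a finite time $T$. For all $t$ sufficiently close to $T$, its principal curvatures $\lambda_i$ satisfy
\begin{equation}\label{typeI}
\frac1{C\sqrt{T-t}}\leq\lambda_i\leq\frac C{\sqrt{T-t}},\qquad
B\big(x_*,C^{-1}\sqrt{T-t}\big)\subset K_t\subset B\big(x_*,C\sqrt{T-t}\big).
\end{equation}
Moreover, every sequence of parabolic dilations about $(x_*,T)$, with factors tending to infinity, has a subsequence converging smoothly to a closed strictly convex ancient solution.
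\end{thm}

Near the Euclidean norm we obtain the full statement of Huisken's theorem in every dimension. No condition other than convexity is imposed on the initial hypersurface.

\begin{thm}\label{thm2}
Let $n\geq2$. There is a neighborhood $\mathcal U$ of the constant function $1$ in $C^\infty(\SS^n)$ such that the following holds for every $F\in\mathcal U$. The solution of \eqref{flow-F} starting from any smooth, closed and strictly convex hypersurface contracts to a point $x_*$ at a finite time $T$, and
\[
\frac{M_t-x_*}{\sqrt{2n(T-t)}}\longrightarrow\Sigma_F
\]
smoothly, and exponentially in the time variable $-\log(T-t)$.
\end{thm}

As \eqref{flow-F} is equivariant under linear maps, the same holds for Wulff shapes close to any centered ellipsoid. For general $F$ the limit in Theorem \ref{thm1} need not be the Wulff shape. Call a function on $\SS^n$ \emph{symmetric} if it is even and depends only on the angle $\vartheta$ to the $x_{n+1}$-axis.

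\begin{thm}\label{thm3}
For every $n\geq2$ there is a symmetric anisotropy $F$ with the following property. Suppose that the support function of a smooth, closed and strictly convex $M_0$ is $sF$, where $s$ is symmetric, nonconstant and monotone in $\vartheta\in[0,\pi/2]$. Then no rescaling of the solution of \eqref{flow-F} converges to $\Sigma_F$ as $t\to T$, even in the Hausdorff distance.
\end{thm}

One may take $s=1+\eps\cos2\vartheta$ with $\eps\neq0$ arbitrarily small. The instability of certain crystalline Wulff shapes was observed in \cite{PP02,NP05}. We do not decide whether the limits in Theorem \ref{thm1} are always self-similar, nor whether \eqref{typeI} holds for all anisotropies when $n\geq3$.

The proof has three steps. First we show, for all $n$, $F$ and $N$, that convex solutions are noncollapsed at small scales. In the isotropic case this is known from \cite{Whi03,And12}. Our argument is modelled on the slab theorem of Wang \cite{Wan11} and uses only barriers. It yields smooth blow-up limits at every point.

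The second step is the main one. If the ratio $w$ of the smallest curvature to the speed reaches a very small minimum $\eps$, the blow-up limit splits off a line. On a cylinder, $w$ is neutral to first order, so the matter is decided at order $\eps^2$. For ancient ovals in the isotropic case, the behavior at this order was found by Angenent, Daskalopoulos and \v Se\v sum \cite{ADS}. In the anisotropic case the terms of order $\eps^2$ have no pointwise sign. We show that when $n=2$, their integral over a cross-section is a total time derivative plus a positive term, which involves the mixed discriminant of $D^2F$ and $D^2N$. For this it is essential to measure tangent vectors in the norm $\xi\mapsto\V(W_F,W_N,[0,\xi])$, where $\V$ is the mixed volume. Minkowski's inequality then controls the total derivative. In the last step, pinching gives \eqref{typeI}, and the exponential convergence follows by linearizing at the Wulff shape, as in \cite[\S9]{WX}.

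The paper is organized as follows. In \S\ref{sec2} and \S\ref{sec3} we collect parabolic estimates and evolution equations. Noncollapsing is proved in \S\ref{sec4}. The pinching estimates occupy \S\ref{sec5} (surfaces) and \S\ref{sec6} (all dimensions, near the Euclidean norm). Theorems \ref{thm1} and \ref{thm2} are proved in \S\ref{sec7}, and Theorem \ref{thm3} in \S\ref{sec8}. Repeated indices are summed.

\section{Preliminaries}\label{sec2}

\subsection{The equation}
Put $b=N\,D^2F$, which is homogeneous of degree zero. Let $h$ be the Euclidean second fundamental form, with eigenvalues $\lambda_1\leq\dots\leq\lambda_n$. The inward speed of \eqref{flow} is $V=b^{ij}(\nu)h_{ij}$. There is $\Lambda\geq1$ such that
\begin{equation}\label{ell}
\Lambda^{-1}|\xi^\top|^2\leq b(\nu)(\xi,\xi)\leq\Lambda|\xi^\top|^2,
\end{equation}
where $\xi^\top$ is the component orthogonal to $\nu$. If $K_t=\{U(\cdot,t)\leq0\}$, the flow reads $U_t=b^{ij}(DU)U_{ij}$ on $M_t$. This form is valid in any linear coordinates, provided $F$ and $N$ are regarded as functions of covectors. By comparison, a ball of radius $R$ inside $K_0$ remains inside $K_t$ if its radius is reduced to $\sqrt{R^2-2n\Lambda t}$. A ball containing $K_0$ still contains $K_t$ if its radius is reduced to $\sqrt{R^2-2nt/\Lambda}$. In particular the maximal time $T$ of a closed smooth solution is finite.

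If $K_t$ lies above the graph of $f(\cdot,t)$, then
\begin{equation}\label{graph}
f_t=b^{ij}(Df)f_{ij},\qquad b^{ij}(q):=b^{ij}(q,-1),\quad 1\leq i,j\leq n.
\end{equation}
The same holds below a graph, with $(-q,1)$ in place of $(q,-1)$. These coefficients satisfy $0\leq(b^{ij})\leq\Lambda$ for all $q$, and are uniformly positive for bounded $q$.

\subsection{Two parabolic estimates}
\begin{lem}\label{lem-int}
Let $K_t$, $-1\leq t\leq0$, be a smooth convex solution with $K_0\supset B(y,a)$, $a\le1$. Let $x\in M_0$ and $|x-y|\leq1/a$. In a backward neighborhood of $(x,0)$ of definite size, the solution is a graph with all derivatives bounded in terms of $a$ and $b$.
\end{lem}
\begin{proof}
Take $y=0$ and $x=|x|e_{n+1}$. For $t\le0$, the upper boundary of $K_t$ over the disc $\{|y'|<a\}$ is the graph of a concave function $f\geq0$. If $f(0,t)\geq2|x|$, then $K_t\supset B(x,a/2)$, and $x$ stays in the interior for a time $ca^2$. Hence $f(0,t)\leq2/a$ for $-ca^2<t\le0$. By concavity, $Df$ is bounded on $\{|y'|\le a/2\}$ for these times. The interior gradient H\"older estimate and the Schauder estimates for \eqref{graph} complete the proof; see \cite{Lie96}.
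\end{proof}

\begin{lem}\label{lem-green}
Let $P$ be a linear uniformly parabolic operator with smooth coefficients on $\overline\Omega\times[-R,0]$, where $\Omega$ is a smooth bounded connected domain, and let $x_0\in\Omega$. Suppose that $u\geq0$ and $Pu\geq g-\eta$, where $g\geq0$ and $\eta\geq0$ is a constant. Then for each compact $Q\subset\Omega\times(-R,0)$,
\[
\int_Q(u+g)\leq C\,\big(u(x_0,0)+\eta\big).
\]
The constant is uniform along smoothly convergent sequences of operators.
\end{lem}
\begin{proof}
Let $\Gamma(x,t)$ be the Dirichlet Green function of $P$ with pole $(x_0,0)$. It is bounded below on $Q$ by a positive constant, and $\int\Gamma(x,t)dx\leq C$. For each $t<0$ we have $u(x_0,0)\geq\int\Gamma u(\cdot,t)+\int_t^0\!\int\Gamma(g-\eta)$. Integrate in $t$.
\end{proof}

\subsection{The anisotropic support function}
Let a strictly convex hypersurface have support function $sF$. Its anisotropic principal radii are the eigenvalues of an endomorphism $\tau[s]$, which depends linearly on $s$ and satisfies $\tau[1]=I$. The flow \eqref{flow-F} is equivalent to
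\begin{equation}\label{gauss}
s_t=-\operatorname{tr}\big(\tau[s]^{-1}\big).
\end{equation}
The elliptic operator $\mathcal L\varphi=\operatorname{tr}\tau[\varphi]-n\varphi$ is self-adjoint and nonpositive with respect to $d\mu_F=F\,dS_{W_F}$, where $S_{W_F}$ is the surface area measure of $W_F$. For $F\equiv1$ it is the Laplacian of $\SS^n$. We also have
\begin{equation}\label{mixed}
(n+1)\V(\varphi F,\varphi F,W_F,\dots,W_F)=\int\varphi\Big(\varphi+\frac1n\mathcal L\varphi\Big)d\mu_F .
\end{equation}
See \cite{Xia13,WX} for these facts and \cite{Sch14} for mixed volumes.

\section{Evolution equations}\label{sec3}

\subsection{Graphs}
Let $f$ be a solution of \eqref{graph} with positive definite Hessian. In this subsection write $h=D^2f$ and $\sigma=f_t>0$, and let subscripts on $b^{ij}$ denote derivatives in $q$. The linearized operator is
\[
L=\pt_t-b^{ij}\pt_i\pt_j-b^{ij}_kh_{ij}\pt_k,\qquad L\sigma=0.
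\]
Greek indices run from $2$ to $n$, and $(h^{\alpha\beta})$ is the inverse of the block $(h_{\alpha\beta})$. Define
\[
W=\min\{h(e,e):e\in\R^n,\ e^1=1\}.
\]
Let $e$ be the minimizing vector field, so that $h_{ij}e^j=W\delta_{i1}$, and put $Y_{ij}=f_{ijk}e^k$. The following computation is of the type used for constant rank theorems \cite{BG09}.

\begin{lem}\label{lem-W}
We have $W_i=Y_{ij}e^j$, $\pt_ie^\alpha=-h^{\alpha\beta}Y_{i\beta}$, and
\begin{align}
LW&=2b^{ij}h^{\alpha\beta}Y_{i\alpha}Y_{j\beta}+2Wb^{ij}_1Y_{ij}+W^2b^{ij}_{11}h_{ij},\label{LW}\\
e(\sigma)&=b^{ij}Y_{ij}+Wb_1^{ij}h_{ij},\qquad
W_t=e(e(\sigma))+h^{\alpha\beta}W_\alpha\sigma_\beta.\label{Wt}
\end{align}
\end{lem}
\begin{proof}
The first two formulas follow by differentiating $h_{ij}e^j=W\delta_{i1}$. They give $W_{ij}=(\pt_i\pt_jh)(e,e)-2h^{\alpha\beta}Y_{i\alpha}Y_{j\beta}$. Differentiating \eqref{graph} twice and contracting with $e\otimes e$ now yields \eqref{LW}. Differentiating it once yields the first identity in \eqref{Wt}. The second follows from $W_t=D^2\sigma(e,e)$ and $e(e^\alpha)=-h^{\alpha\beta}W_\beta$.
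\end{proof}

\begin{corr}\label{cor-convex}
A closed strictly convex solution remains strictly convex on $[0,T)$, and the inradius of $K_t$ tends to zero as $t\to T$.
\end{corr}
\begin{proof}
The speed stays positive by the maximum principle. At a point where $m(t)=\min_{M_t}\lambda_1/V$ is attained, write $M_t$ as a graph over its tangent plane, with the first axis along the principal direction of $\lambda_1$. Then $W/\sigma\geq m$ nearby, with equality at the point. By \eqref{LW}, $m'\geq-Cm$ in the barrier sense on compact subintervals of $[0,T)$, as long as $m>0$. So $m$ stays positive. If the inradius did not tend to zero, Lemma \ref{lem-int} would allow the solution to be continued past $T$.
\end{proof}

\subsection{Slices of a surface}\label{sec-slice}
Let $n=2$ and choose linear coordinates $(x',z)\in\R^2\times\R$, not necessarily orthogonal. Suppose that the slices $\{z=\text{const}\}$ of a convex solution are strictly convex curves, with support functions $s(\theta,z,t)$. Put
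\[
e_\theta=(\cos\theta,\sin\theta),\quad\D=\pt_\theta^2+1,\quad r=\D s,\quad p=s_z,\quad W=-s_{zz},\quad\sigma=-s_t.
\]
The surface is $X=(se_\theta+s_\theta e_\theta',z)$, with outward conormal $(e_\theta,-p)$. With respect to this conormal the speed is $\sigma$, and the second fundamental form is $\operatorname{diag}(r,W)$ in the basis $X_\theta,X_z$. Hence
\begin{equation}\label{Wsigma}
\frac W\sigma=\frac{h(X_z,X_z)}V=\min\Big\{\frac{h(\xi,\xi)}V:\ \xi\text{ tangent},\ z(\xi)=1\Big\}.
\end{equation}
Write $F(\theta,p)$ for $F(e_\theta,-p)$, and likewise for $N$. The basis dual to $X_\theta,X_z$ is $(e_\theta',-p_\theta)/r$, $(0,1)$. Evaluating $D^2F$ on it, we find that the flow is
\begin{equation}\label{slice}
s_t=-\frac{\beta(\theta,p,p_\theta)}{r}+a(\theta,p)s_{zz},
\end{equation}
where $a=NF_{pp}$ and
\begin{equation}\label{beta}
\beta(\theta,p,p')=N\big(F+F_{\theta\theta}-pF_p+2F_{p\theta}p'+F_{pp}p'^2\big).
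\end{equation}
The linearization of the right-hand side of \eqref{slice} is the elliptic operator
\[
\M\varphi=\frac\beta{r^2}\D\varphi-\frac{\beta_p\varphi_z+\beta_{p'}\varphi_{z\theta}}r-a_pW\varphi_z+a\varphi_{zz}.
\]
The functions $\sigma$, $p$, $\cos\theta$ and $\sin\theta$ are annihilated by $\pt_t-\M$. Differentiating \eqref{slice} twice in $z$ gives $(\pt_t-\M)W=E$, where
\begin{equation}\label{E}
\begin{split}
E={}&\frac{2\beta}{r^3}r_z^2+\frac2{r^2}(\beta_pW+\beta_{p'}W_\theta)r_z
+\frac1r\big(\beta_{pp}W^2+2\beta_{pp'}WW_\theta+\beta_{p'p'}W_\theta^2\big)\\
&+a_{pp}W^3-2a_pWW_z .
\end{split}
\end{equation}

\section{Noncollapsing and blow-up limits}\label{sec4}

In this section $n$, $F$ and $N$ are arbitrary. From now on a \emph{solution} is a maximal closed strictly convex solution of \eqref{flow}, unless it is called ancient.

\subsection{The noncollapsing estimate}
\begin{thm}\label{thm-nc}
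There is $\delta_0=\delta_0(n,\Lambda)>0$, and for each solution there is $r_0>0$, with the following property. If $t_0\in[T/2,T)$, $x\in K_{t_0}$ and $0<r\leq r_0$, then $K_{t_0-r^2}\cap B(x,r)$ contains a ball of radius $\delta_0r$.
\end{thm}

Fix $x\in K_{t_0}$. For $r^2\le t_0$, let $\iota(r)$ be the minimal width of the convex set $K_{t_0-r^2}\cap B(x,r)$.

\begin{lem}\label{lem-slab}
There is $\delta=\delta(n,\Lambda)\in(0,1)$ such that $\iota(r)\leq\delta r$ implies $\iota(r')\leq16\,\iota(r)$ whenever $r\leq r'\leq32r$ and $r'^2\leq t_0$.
\end{lem}
\begin{proof}
Normalize so that $x=0$, $t_0=0$ and $r=1$. Suppose that the width $\iota=\iota(1)$ is attained in the direction $e_{n+1}$. By convexity $|x_{n+1}|\leq\iota\max\{1,|x|\}$ on $K_{-1}$. Put $A=128\sqrt{n\Lambda}$, $R=8A$ and $\omega=\delta R\leq1$. Then $|x_{n+1}|\leq\omega$ on $K_t\cap \overline B(0,R)$ for $t\geq-1$.

We claim that for small $\delta$ the projection of $K_{-1}$ to $\R^n$ contains the disc $D_A=\{|y|<A\}$. If not, we may assume that $x_1\leq A$ on $K_{-1}$. Let $m(t)$ be the maximum over $K_t\cap\overline B(0,R)$ of
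\[
\Phi=x_1+\frac{x_{n+1}^2}\omega-\frac{|x|^2}{4R}.
\]
For $-1\le t\leq0$ we have $m(t)\geq\Phi(0)=0$, while $\Phi\leq A+1-2A<0$ on $K_t\cap\pt B(0,R)$. So the maximum is attained inside the ball. There $\Phi_1\geq1/2$ and $|D\Phi|\leq4$. Thus the point lies on $M_t$, with $\nu=D\Phi/|D\Phi|$ and $|e_{n+1}^\top|^2\geq\nu_1^2\geq1/64$. By \eqref{ell},
\[
m'\leq-b^{ij}(\nu)\Phi_{ij}\leq-\frac1{32\Lambda\omega}+\frac{n\Lambda}{2R}.
\]
As $m(-1)\leq A+1$, this forces $m(0)<0$ when $\delta$ is small. The claim follows.

For $t\leq-1$, the part of $K_t$ over $D_A$ therefore lies between the graphs of a convex function $f^-(\cdot,t)$ and a concave function $f^+(\cdot,t)$. Let $\ell^\pm$ be the affine functions tangent to $f^\pm(\cdot,-1)$ at $0$. Then $\ell^+\geq\ell^-$ on $D_A$ and $\ell^+(0)-\ell^-(0)\leq\iota$.

Fix $t_1\in[-32^2,-1]$. The function $u=f^+-\ell^-$ is concave and nonnegative on $D_A$ for $t\le-1$. Put $u_0=u(0,t_1)$. Then $u(\cdot,t_1)\leq2u_0$ on $D_A$, and $u(\cdot,t_1)\geq u_0/2$ on $D_{A/2}$. The function
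\[
\ell^-+\frac{u_0}2\Big(1-\frac{4|y|^2+8n\Lambda(t-t_1)}{A^2}\Big)
\]
is a subsolution of the graph equation. It lies below $f^+$ on the parabolic boundary of $D_{A/2}\times[t_1,-1]$. Since $8n\Lambda\cdot32^2=A^2/2$, we obtain $\iota\geq u(0,-1)\geq u_0/4$. Hence $f^+(\cdot,t_1)\leq\ell^-+8\iota$ on $D_A$. In the same way $f^-(\cdot,t_1)\geq\ell^+-8\iota\geq\ell^--8\iota$. So $K_{t_1}\cap B(0,A)$ has width at most $16\iota$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-nc}]
Suppose $\iota(r)\leq\delta r$. The hypothesis of Lemma \ref{lem-slab} is then inherited by the scales $32^kr\le\sqrt{t_0}$. Iterating up to the scale $\sqrt{t_0}$ gives
\[
\iota(\sqrt{t_0})\leq16\,\delta r\,(\sqrt{t_0}/r)^{4/5}\le 16\,T^{2/5}r^{1/5}.
\]
The left-hand side is the width of $K_0\cap B(x,\sqrt{t_0})$, which is bounded below independently of $x$ and $t_0\ge T/2$. Thus $\iota(r)>\delta r$ for all $r\leq r_0$. Finally, the inradius of a convex body is at least a dimensional multiple of its minimal width.
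\end{proof}

\subsection{Compactness}
\begin{prop}\label{prop-cpt}
Let $(F_j,N_j)\to(F,N)$ smoothly, and let $K^j_t$ be solutions of the corresponding flows, with maximal times $T_j$. There are $T_j'<T_j$ with the following property. If $t_j\in[T_j',T_j)$, $x_j\in M^j_{t_j}$ and $V_j=V(x_j,t_j)$, then the flows
\begin{equation}\label{rescale}
V_j\big(K^j_{t_j+t/V_j^2}-x_j\big)
\end{equation}
subconverge smoothly on compact subsets of $\R^{n+1}\times(-\infty,0]$. The limit is a convex ancient solution with nonempty interior and $V>0$. It satisfies the conclusion of Theorem \ref{thm-nc} for all $r>0$.
\end{prop}
\begin{proof}
The inradius of $K^j_{t_j}\cap B(x_j,r)$, divided by $r$, decreases continuously from $1/2$ to $0$ as $r$ increases. Let $\varrho_j$ be a radius at which it equals $1/4$. By Corollary \ref{cor-convex} we can choose $T_j'$ so that $\varrho_j$ is at most $1/j$ times the radius $r_0$ of the $j$th solution.

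Rescale first by $1/\varrho_j$. By Lemma \ref{lem-int}, a subsequence converges smoothly to a convex ancient solution $K_t$, $t\le0$, which is noncollapsed at all scales. The inradius of $K_0\cap B(0,1)$ is $1/4$, so $K_0$ is not a half-space.

Suppose that $V$ vanishes at some point at time $t$. By the strong maximum principle it vanishes on the component of $M_t$ through that point, which is then a hyperplane. So $K_t$ is a slab or a half-space. In the first case all earlier $K_{t'}$ have flat boundary and hence equal $K_t$, contradicting noncollapsing. In the second case comparison with large inscribed balls gives $K_0=K_t$, which is also impossible. Thus $V>0$. In particular $\varrho_jV_j$ has a positive limit, and we may rescale by $V_j$ instead.
\end{proof}

The following corollary is immediate by contradiction.

\begin{corr}\label{cor-cpt}
There is a constant $C$, locally uniform in $(F,N)$, such that every solution has these properties for $t$ close to $T$. For each $x\in M_t$ we have $|\nabla V|\leq CV^2$ at $x$, and $K_t$ contains a ball of radius $1/(CV(x,t))$. In particular $\min_{M_t}V\to\infty$ as $t\to T$.
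\end{corr}

\subsection{Failure of pinching}
Fix a norm $\|\cdot\|$ on $\R^{n+1}$. The \emph{pinching ratio} is the scale invariant function
\[
w(x,t)=\min_{\xi\in T_xM_t\setminus\{0\}}\frac{h(\xi,\xi)}{V\|\xi\|^2}.
\]

\begin{lem}\label{lem-select}
In the setting of Proposition \ref{prop-cpt}, suppose that $m_j:=\liminf_{t\to T_j}\min_{M_t^j}w$ tends to $0$. Then $(x_j,t_j)$ can be chosen so that, for some positive $\eps_j\to0$, the rescaled flows \eqref{rescale} satisfy
\begin{equation}\label{select}
w\geq\eps_j\quad\text{for }-j\leq t\leq0,\qquad w(0,0)\leq\eps_j+o(\eps_j^2),
\end{equation}
and their limit satisfies $|\nabla V|\leq CV^2$.
\end{lem}
\begin{proof}
If $m_j>0$, put $\eps_j=m_j-m_j^3$. Then $w\geq\eps_j$ for all times near $T_j$, and $w\leq m_j+m_j^3$ at points arbitrarily close to the final time. If $m_j=0$, there are times $t_j$ arbitrarily close to $T_j$ at which $w$ attains its minimum over $[0,t_j]$. Let $\eps_j\le1/j$ be this minimum, which is positive by Corollary \ref{cor-convex}. In both cases Corollary \ref{cor-cpt} gives the result if $t_j$ is taken late enough.
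\end{proof}

\section{The pinching estimate for surfaces}\label{sec5}

Let $n=2$, fix $F$ and $N$, and define $w$ using the norm
\[
\|\xi\|=\V(W_F,W_N,[0,\xi]).
\]
This is a multiple of the support function of the mixed projection body of $W_F$ and $W_N$.

\begin{prop}\label{prop-pinch2}
There is $c=c(F,N)>0$ such that every solution satisfies $w\geq c$ for $t$ close to $T$.
\end{prop}

Suppose not, and take a sequence as in Lemma \ref{lem-select}. We often drop the index $j$, and we pass to subsequences without comment.

\subsection{Adapted coordinates}
At the base point of the $j$th flow, let $e_3$ be a tangent vector realizing $w$, with $\|e_3\|=1$. Choose a linear function $z$ with $z(e_3)=1$ and $|z(\xi)|\leq\|\xi\|$ for all $\xi$. Complete it to coordinates $(x',z)$ with $x'(e_3)=0$ and $x'$ orthonormal on $\ker z$. These coordinate systems converge as $j\to\infty$. By \eqref{Wsigma} and \eqref{select}, wherever the slices of \S\ref{sec-slice} are defined and $-j\le t\le0$,
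\begin{equation}\label{Gdef}
G_j:=\frac{W-\eps\sigma}{\eps^2}\geq0,\qquad\text{and}\qquad G_j=o(1)\ \text{ at the base point.}
\end{equation}

In the limiting coordinates, let $B$, $B_1$, $B_2$ be the values of $\beta$, $\beta_p$, $\beta_{p'}$ at $p=p'=0$. They are functions of $\theta$, and $B>0$. The next lemma is the reason for our choice of norm.

\begin{lem}\label{lem-ell}
There is $\ell\in C^\infty(\SS^1)$ with $\D\ell=B_1-B_2'$.
\end{lem}
\begin{proof}
For $v\in\R^2$ let $\pi_v(x',z)=x'-zv$. The planar body $\pi_vW_F$ has support function $F(\theta,v\cdot e_\theta)$, and similarly for $W_N$. By \eqref{beta}, the integral
\[
\int_{\SS^1}\beta(\theta,v\cdot e_\theta,v\cdot e_\theta')\,d\theta
\]
is twice the mixed area of $\pi_vW_F$ and $\pi_vW_N$. By the projection formula for mixed volumes \cite[Theorem 5.3.1]{Sch14}, it is a constant multiple of $\|(v,1)\|$. This is minimal at $v=0$. Differentiating there gives $\int(B_1-B_2')e_\theta\,d\theta=0$, which is the solvability condition for $\ell$.
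\end{proof}

\subsection{The limit is a cylinder}
\begin{lem}\label{lem-cyl}
The limit flow is the product of $\R e_3$ with an ancient flow of closed strictly convex curves. For $t\leq-1$,
\begin{equation}\label{cylest}
C^{-1}|t|^{1/2}\leq r\leq C|t|^{1/2},\qquad\sigma=B/r,\qquad|\sigma_\theta|+|t||\sigma_t|\leq C\sigma .
\end{equation}
\end{lem}
\begin{proof}
In the limit, $e_3$ is a null vector of $h$ at the base point. Since $V>0$, the slices are strictly convex nearby, and $W=0$ at the base point. The first term of \eqref{E} is nonnegative, and each other term contains a factor $W$ or $W_\theta$. By the strong maximum principle, $W$ vanishes in a backward neighborhood. So $z\mapsto X(\theta,z,0)$ is a straight segment in the direction $e_3$. The same argument applies at the endpoints of any such segment, so $M_0$ contains the line $\R e_3$. The convex sets $K_t\supset K_0$ therefore split as $K_t'\times\R$.

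The curves $\pt K_t'$ have curvature comparable to $V$, and $1/V$ is Lipschitz along them. An unbounded curve with these properties has infinite total curvature, which a convex curve cannot have. So the curves are closed. By \eqref{slice} they satisfy $s_t=-B/r$, and the enclosed area is $|K_0'|+|t|\int B\,d\theta$. By noncollapsing $K_t'$ contains a disc of radius $c|t|^{1/2}$, so its diameter is at most $C|t|^{1/2}$ for $t\le-1$. Lemma \ref{lem-int} gives scale invariant upper bounds for the curvature and its derivatives. The curvature is at least $c|t|^{-1/2}$ at some point, and hence everywhere, because $1/V$ is Lipschitz. This proves \eqref{cylest}.
\end{proof}

Thus the functions $s_j$ are defined on domains exhausting $\SS^1\times\R\times(-\infty,0]$, and they converge smoothly to a function $s(\theta,t)$. The operators $\M$ converge to
\[
\M_0\varphi=\frac B{r^2}\D\varphi-\frac{B_1\varphi_z+B_2\varphi_{z\theta}}r+a\varphi_{zz},\qquad a=a(\theta,0).
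\]
On the limit cylinder, $r_t=-\D\sigma$ and $\sigma_t=Br^{-2}\D\sigma$. We define there
\[
k_1=B_1\sigma+B_2\sigma_\theta,\qquad
k_2=\beta_{pp}\sigma^2+2\beta_{pp'}\sigma\sigma_\theta+\beta_{p'p'}\sigma_\theta^2,
\]
with the derivatives of $\beta$ evaluated at $p=p'=0$.

\subsection{Second order expansion}
\begin{lem}\label{lem-exp}
There are smooth functions $f(\theta,t)$ and $G(\theta,z,t)\geq0$, defined for $t<0$, such that
\begin{align}
f_t&=\frac B{r^2}\D f+\frac{k_1}r,\label{feq}\\
(\pt_t-\M_0)G&=\frac{2B}{r^3}(\D f-z\D\sigma)^2+\frac{2k_1}{r^2}(\D f-z\D\sigma)+\frac{k_2}r.\label{Geq}
\end{align}
\end{lem}
\begin{proof}
We work on the $j$th flow. Constants may depend on the compact set under consideration, but not on $j$. We have $(\pt_t-\M)G_j=E/\eps^2$, and $E\geq cr_z^2-C(W^2+|DW|^2)$ by \eqref{E}. Write $W=\eps\sigma+u$, where $u=\eps^2G_j$ tends to zero smoothly. Then
\[
(\pt_t-\M)G_j+2C\big(uG_j+Du\cdot DG_j\big)\geq c\,\frac{r_z^2}{\eps^2}-C'.
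\]
We regard the left-hand side as a linear operator acting on $G_j$. By \eqref{Gdef} and Lemma \ref{lem-green}, $G_j$ and $r_z^2/\eps^2$ are locally bounded in $L^1$ on $\{t<0\}$. Hence $W$ and $r_z$ are $O(\eps)$ in $L^1_{\rm loc}$.

Fix $\chi\in C_c^\infty(\R)$ with $\int\chi=1$, and put $\bar p(t)=\pi^{-1}\iint\chi(z)\,p\,e_\theta\,d\theta\,dz\in\R^2$. We have $\D p=r_z$ and $p_z=-W$, and the kernel of $\D$ is spanned by $\cos\theta$ and $\sin\theta$. By the Poincar\'e inequality, $p-\bar p(t)\cdot e_\theta=O(\eps)$ in $L^1_{\rm loc}$. Next, $p_t=\M p$ is a linear combination of $r_z$, $W$ and $DW$, with smoothly convergent coefficients. Integrating by parts shows that $\bar p'=O(\eps)$ in $L^1_{\rm loc}$. Consequently
\[
P_j=\frac{p-\bar p(-1)\cdot e_\theta}\eps
\]
is locally bounded in $L^1$. As $(\pt_t-\M)P_j=0$, it is locally bounded in every $C^k$. Since $W/\eps=-\pt_zP_j$ and $r_z/\eps=\D P_j$, the same is true of $E/\eps^2$. The equation for $G_j$ and its $L^1$ bound then give local $C^k$ bounds for $G_j$.

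So $P_j\to P$ and $G_j\to G\geq0$ smoothly on compact subsets of $\{t<0\}$. In particular $W/\eps\to\sigma$, and thus $P=f(\theta,t)-z\sigma$ for some $f$. The equation $(\pt_t-\M_0)P=0$ is \eqref{feq}. Dividing \eqref{E} by $\eps^2$ and passing to the limit gives \eqref{Geq}.
\end{proof}

The dependence of the right-hand side of \eqref{Geq} on $z$ can be removed. Put
\[
\widetilde G=G-z^2\sigma_t+2zf_t .
\]
Differentiating the equations for $\sigma$ and $f$ in $t$, we compute
\begin{align*}
(\pt_t-\M_0)(-z^2\sigma_t)&=-\frac{2B}{r^3}z^2(\D\sigma)^2-\frac{2z\,\pt_tk_1}r+2a\sigma_t,\\
(\pt_t-\M_0)(2zf_t)&=\frac{4B}{r^3}z\,\D\sigma\,\D f+\frac{2z\,\pt_tk_1}r+\frac{2zk_1\D\sigma}{r^2}+\frac2r(B_1f_t+B_2f_{t\theta}).
\end{align*}
When these are added to \eqref{Geq}, all terms containing $z$ cancel. Using \eqref{feq}, we obtain
\begin{equation}\label{Seq}
(\pt_t-\M_0)\widetilde G=S(\theta,t):=\frac1r\big(k_2+2ar\sigma_t+2f_t\D f+2B_1f_t+2B_2f_{t\theta}\big).
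\end{equation}

\subsection{The integral of the source}
For functions on $\SS^1$ let $Q(\varphi,\psi)=\int\varphi\D\psi\,d\theta$.

\begin{lem}\label{lem-key}
We have
\begin{equation}\label{key}
\int_{\SS^1}Sr\,d\theta=\int_{\SS^1}\Theta\sigma^2\,d\theta+\frac d{dt}Q(f+\ell,f+\ell),
\end{equation}
where $\ell$ is given by Lemma \ref{lem-ell} and
\[
\Theta=\big[N_{pp}(F+F_{\theta\theta})+F_{pp}(N+N_{\theta\theta})-2N_{p\theta}F_{p\theta}\big]_{p=0}>0 .
\]
Moreover, $Q(f+\ell,s)$ is independent of $t$.
\end{lem}
\begin{proof}
The terms of \eqref{Seq} containing $f$ contribute $2\int f_t\D(f+\ell)\,d\theta$, which is the last term of \eqref{key}. For the others, note that $r\sigma_t=\sigma\D\sigma$ and $\beta_{p'p'}=2a$. Integration by parts gives
\[
\int(k_2+2a\sigma\D\sigma)\,d\theta=\int\big(\beta_{pp}-\pt_\theta\beta_{pp'}+2a+a_{\theta\theta}\big)\sigma^2d\theta .
\]
At $p=p'=0$, formula \eqref{beta} yields
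\begin{align*}
\beta_{pp}&=N_{pp}(F+F_{\theta\theta})+2N_pF_{p\theta\theta}+NF_{pp\theta\theta}-NF_{pp},\\
\pt_\theta\beta_{pp'}&=2N_{p\theta}F_{p\theta}+2N_pF_{p\theta\theta}+2N_\theta F_{pp\theta}+2NF_{pp\theta\theta},\\
2a+a_{\theta\theta}&=2NF_{pp}+N_{\theta\theta}F_{pp}+2N_\theta F_{pp\theta}+NF_{pp\theta\theta}.
\end{align*}
All derivatives of order three and four cancel, and what remains is $\Theta$. This is twice the mixed discriminant of the Hessians of $F$ and $N$ on the plane spanned by $(e_\theta',0)$ and $(0,1)$. Both are positive definite, so $\Theta>0$.

Finally, by \eqref{feq} and $r_t=-\D\sigma$,
\[
\frac d{dt}\int(f+\ell)r\,d\theta=\int\big(\sigma\D f+k_1-(f+\ell)\D\sigma\big)d\theta=\int(k_1-\sigma\D\ell)\,d\theta=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-pinch2}]
For $\tau\geq1$ define
\[
\Gamma(\tau)=\int_{-\tau}^{-1}\!\int_{\SS^1}Sr\,d\theta\,dt,\qquad y(\tau)=\tau\,\|f_t(\cdot,-\tau)\|_{L^2(\SS^1)}.
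\]
We prove three inequalities, with positive constants independent of $\tau$:
\begin{equation}\label{three}
\Gamma\geq c\log\tau-C,\qquad\tau\Gamma'\geq cy^2-C,\qquad\Gamma\leq C(1+y).
\end{equation}
Together they give $\Gamma>0$ and $\tau\Gamma'\geq c'\Gamma^2$ for all large $\tau$. Then $\Gamma$ becomes infinite at a finite $\tau$, which is the desired contradiction.

Minkowski's inequality in the plane states that $Q(\varphi,\varphi)Q(s,s)\leq Q(\varphi,s)^2$ for every smooth $\varphi$. Here $Q(s,s)=2|K_t'|$ is bounded below and $Q(f+\ell,s)$ is constant. So $Q(f+\ell,f+\ell)\leq C$ for $t\leq-1$. Since $\int\Theta\sigma^2d\theta\geq c/|t|$, integrating \eqref{key} gives the first inequality.

By \eqref{feq}, $\D(f+\ell)=r^2f_t/B-rk_1/B+\D\ell$. The last two terms are bounded, by \eqref{cylest}. So \eqref{key} gives, at $t=-\tau$,
\[
\Gamma'\geq2\int f_t\D(f+\ell)\,d\theta\geq c\tau\int f_t^2d\theta-C\int|f_t|\,d\theta,
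\]
and the second inequality follows.

For the third, fix $\tau$ and put $A=1+y(\tau)$. Since $G\geq0$, at time $-\tau$ we have
\[
\widetilde G\geq-(C+A)\frac{\sigma z^2}\tau-\frac{\tau f_t^2}{A\sigma}.
\]
Let $g(\theta,t)$ solve $g_t-Br^{-2}\D g=S$ on $[-\tau,-1]$, with $g=-\tau f_t^2/(A\sigma)$ at time $-\tau$. Consider the barrier
\[
Z(z,t)=(z^2+\tau)\exp\Big(C_1\int_{-\tau}^t\frac{dt'}{\sqrt{\tau|t'|}}\Big)\leq e^{2C_1}(z^2+\tau).
\]
We have $|k_1|\leq C|t|^{-1/2}$ and $(z^2+\tau)/\sqrt{\tau|t|}\geq\max\{1,2|z||t|^{-1/2}\}$. Hence for a large $C_1$, independent of $\tau$,
\[
\sigma^{-1}(\pt_t-\M_0)(\sigma Z)=Z_t+\frac{k_1}BZ_z-aZ_{zz}\geq0 .
\]
Thus $\widetilde G-g+(C+A)\sigma Z/\tau$ is a supersolution of $\pt_t-\M_0$ on $\SS^1\times\R\times[-\tau,-1]$. It is nonnegative initially, and it is bounded below by a negative multiple of $1+z^2$ because $G\ge0$. By the Phragm\'en--Lindel\"of maximum principle it is nonnegative. At $z=0$, $t=-1$ this reads
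\[
g(\theta,-1)\leq G(\theta,0,-1)+CA\leq C'A .
\]
On the other hand $\frac d{dt}\int gr\,d\theta=\int Sr\,d\theta$, since $B/r=\sigma$ and $r_t=-\D\sigma$. Therefore
\[
\Gamma(\tau)=\int gr\,d\theta\Big|_{t=-1}+\frac\tau A\int\frac{rf_t^2}\sigma\,d\theta\Big|_{t=-\tau}\leq CA+\frac{Cy^2}A\leq C'(1+y).
\]
This proves \eqref{three} and the proposition.
\end{proof}

\section{The pinching estimate in higher dimensions}\label{sec6}

Now let $n\geq2$ and $N=F$, and define $w$ using the Euclidean norm, so that $w=\lambda_1/V$.

\begin{prop}\label{prop-pinchn}
There are $c>0$ and a neighborhood of $1$ in $C^\infty(\SS^n)$ such that, for $F$ in this neighborhood, every solution of \eqref{flow-F} satisfies $w\geq c$ for $t$ close to $T$.
\end{prop}
\begin{proof}
Otherwise Lemma \ref{lem-select} applies with $F_j\to1$. Write the $j$th flow as the graph of a convex function $f_j$ over the tangent plane at the base point, with the first axis along the principal direction of $\lambda_1$. On a fixed backward neighborhood $\Omega\times[-R,0]$ of the origin, $f_j$ converges smoothly to a graphical mean curvature flow with $\sigma>0$. We use the notation of Lemma \ref{lem-W} and put $q=Df$, $v^2=1+|q|^2$. The coefficients $b^{ij}$ converge smoothly to $\delta_{ij}-q_iq_j/v^2$.

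By \eqref{select}, $h(\xi,\xi)\geq\eps\sigma(|\xi|^2+(q\cdot\xi)^2)$ for all $\xi\in\R^n$. Hence
\[
G=\frac{W-\eps\sigma}{\eps^2\sigma}\geq0,\qquad G(0,0)=o(1),\qquad(h^{\alpha\beta})\leq C/\eps.
\]
We have $\widehat LG=LW/(\eps^2\sigma)$, where $\widehat Lu=\sigma^{-1}L(\sigma u)$ has no term of order zero.

\smallskip
\emph{Step 1: a differential inequality on $\{G\leq1\}$.} On this set $|e|^2+(q\cdot e)^2\leq1+\eps$. So $e-e_1$, $q_1$ and $h(e_1,\cdot)$ are $O(\sqrt\eps)$. Also
\begin{equation}\label{DW}
DW/\eps=(1+\eps G)D\sigma+\eps\sigma DG .
\end{equation}
In the basis $e,e_2,\dots,e_n$, the components of $Y$ are $e(W)$, $W_\alpha$ and $Y_{\alpha\beta}$. In the same basis $b^{11}=1+o(1)$, $b^{1\alpha}=o(1)$ and $b_1^{1\alpha}=-q_\alpha/v^2+o(1)$. The components $b_1^{11}$ and $b_1^{\alpha\beta}$ are $o(1)$, and
\[
b_1^{ij}h_{ij}=o(1),\qquad b^{ij}_{11}h_{ij}=2h_{\alpha\beta}q_\alpha q_\beta/v^4+o(1).
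\]
Define
\[
Z_\alpha=\frac{W_\alpha}\eps-\frac{\sigma h_{\alpha\beta}q_\beta}{v^2},\qquad
J=h^{\alpha\beta}Z_\alpha Z_\beta+\frac1{\eps^2}\sum_\gamma h^{\alpha\beta}Y_{\gamma\alpha}Y_{\gamma\beta}.
\]
As $h$ is bounded, $J$ also controls the Euclidean norms of $(Z_\alpha)$ and $(Y_{\alpha\beta}/\eps)$. Divide \eqref{LW} by $\eps^2$. The leading terms not containing $Y_{\alpha\beta}$ form a square:
\[
\frac{2h^{\alpha\beta}W_\alpha W_\beta}{\eps^2}-\frac{4\sigma q_\alpha W_\alpha}{\eps v^2}+\frac{2\sigma^2h_{\alpha\beta}q_\alpha q_\beta}{v^4}=2h^{\alpha\beta}Z_\alpha Z_\beta .
\]
The part of the first term of \eqref{LW} that is quadratic in $Y_{\alpha\beta}$ dominates a multiple of the second term of $J$. By \eqref{DW}, all remaining terms are $o(1)(1+J+|DG|)$. Hence
\begin{equation}\label{LG}
\widehat LG\geq cJ-o(1)(1+|DG|)\qquad\text{on }\{G\leq1\}.
\end{equation}

\emph{Step 2: integral estimates.} Let $\zeta=(1-G)_+$ and $u=1-\zeta^3$. Then $u$ is $C^2$, $u\geq0$ and $u(0,0)=o(1)$. By \eqref{LG},
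\[
\widehat Lu=3\zeta^2\widehat LG+6\zeta\,b^{ij}G_iG_j\geq c\,\zeta^2(J+|DG|^2)-o(1)
\]
everywhere. Lemma \ref{lem-green} shows that, in $L^1_{\rm loc}(\Omega\times(-R,0))$,
\begin{equation}\label{L1}
\zeta\to1,\qquad\zeta^2(J+|DG|^2)\to0 .
\end{equation}
By \eqref{DW} and \eqref{L1}, the limit flow satisfies $q_1=0$ and $\sigma_\alpha=\sigma h_{\alpha\beta}q_\beta/v^2$. This says that its mean curvature $H=\sigma/v$ is constant in space. The evolution equation of $H$ then gives
\begin{equation}\label{Hprime}
H'(t)=H\textstyle\sum_i\lambda_i^2>0 .
\end{equation}

\emph{Step 3: the contradiction.} On $\{G\le1\}$ we have $e(\sigma)=o(1)$, because $\sigma_1=0$ in the limit. The first identity in \eqref{Wt} and \eqref{DW} therefore give $|e(\sigma)|/\eps\leq CJ^{1/2}+o(1)(1+|DG|)$ there. Also $|\operatorname{div}e|=|h^{\alpha\beta}Y_{\alpha\beta}|\leq C(\eps J)^{1/2}$. So $\zeta e(\sigma)/\eps$ and $\zeta\operatorname{div}e$ tend to zero in $L^2_{\rm loc}$.

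Multiply the second identity in \eqref{Wt} by $\varphi\zeta^3/\eps$, where $\varphi\in C_c^\infty(\Omega\times(-R,0))$, and integrate. Since $\zeta^3G_t=-\pt_t\zeta^4/4$,
\[
\int\varphi\zeta^3\frac{W_t}\eps=\int\varphi\zeta^3\big((1+\eps G)\sigma_t+\eps\sigma G_t\big)\longrightarrow\int\varphi\sigma_t .
\]
Next, by \eqref{L1},
\[
\int\varphi\zeta^3\frac{e(e(\sigma))}\eps=-\int\frac{e(\sigma)}\eps\big(\zeta^3e(\varphi)+\varphi\zeta^3\operatorname{div}e-3\varphi\zeta^2e(G)\big)\longrightarrow0 .
\]
Finally, $h^{\alpha\beta}W_\alpha\sigma_\beta/\eps=h^{\alpha\beta}Z_\alpha\sigma_\beta+\sigma q_\alpha\sigma_\alpha/v^2$. By \eqref{DW} we have $h^{\alpha\beta}\sigma_\alpha\sigma_\beta\leq C(1+J+\eps|DG|^2)$ on $\{G\le1\}$, so the term containing $Z$ disappears in the limit. We conclude that the limit flow satisfies $\sigma_t=\sigma\,q\cdot D\sigma/v^2$. But $\sigma=H(t)v$ gives $\sigma_t=H'v+\sigma\,q\cdot D\sigma/v^2$. Thus $H'=0$, contradicting \eqref{Hprime}.
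\end{proof}

\section{Contraction and smooth convergence}\label{sec7}

\subsection{Proof of Theorem \ref{thm1}}\label{sec7-1}
The following argument applies whenever $w\geq c$ for $t$ close to $T$. Let $V_0(t)=\min_{M_t}V$. All principal curvatures are at least $c'V_0$, so $K_t$ lies in a ball of radius $1/(c'V_0)$ by Blaschke's rolling theorem. By Corollary \ref{cor-cpt} it contains a ball of radius $1/(CV_0)$. Comparison with balls shows that $T-t$ is comparable to $V_0^{-2}$. Hence $K_t$ contracts to a point $x_*$, and the lower curvature bound and the outer inclusion in \eqref{typeI} hold. Lemma \ref{lem-int}, applied at the scale $\sqrt{T-t}$, gives
\begin{equation}\label{deriv}
|\nabla^mh|\leq C_m(T-t)^{-(m+1)/2},\qquad m\geq0 .
\end{equation}
The support function of $K_t-x_*$ in any direction is the integral over $[t,T)$ of the speed at the point with that normal. It is therefore at least $c\sqrt{T-t}$, which is the inner inclusion. The last assertion of the theorem follows from \eqref{typeI} and \eqref{deriv}. By Proposition \ref{prop-pinch2}, this proves Theorem \ref{thm1}.\qed

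\subsection{Proof of Theorem \ref{thm2}}
By Proposition \ref{prop-pinchn} and \S\ref{sec7-1}, the estimates \eqref{typeI} and \eqref{deriv} hold for $F$ near $1$. The constants are uniform for any given finite number of derivatives. Let $(1+\varphi)F$ be the support function of $(K_t-x_*)/\sqrt{2n(T-t)}$, and put $\varsigma=-\frac12\log(T-t)$. By \eqref{gauss},
\begin{equation}\label{lin}
\pt_\varsigma\varphi=1+\varphi-\frac1n\operatorname{tr}\big(\tau[1+\varphi]^{-1}\big)=\Big(2+\frac1n\mathcal L\Big)\varphi+O(\|\varphi\|_{C^2}^2).
\end{equation}

We first claim that for given $k$ and $\eta>0$, if $F$ is close enough to $1$, then every solution satisfies $\|\varphi\|_{C^k}\leq\eta$ for $t$ close to $T$. Otherwise, rescaling suitable solutions with $F_j\to1$ gives a closed convex ancient mean curvature flow with $\lambda_1\geq cH$. It contracts to the origin and is not a shrinking sphere. This is impossible: by Huisken and Sinestrari \cite{HS15}, for $n\geq2$ every closed convex ancient solution with $\lambda_1\geq cH$ is a shrinking sphere.

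For $F\equiv1$ the eigenvalues of $2+\mathcal L/n$ are $2,1,-2/n,\dots$. For $F$ near $1$ this operator therefore has no spectrum in $(-1/n,1/2)$. Let $\varphi_\pm$ be the projections of $\varphi$ to the positive and negative spectral subspaces, and $I_\pm=\|\varphi_\pm\|_{L^2(\mu_F)}^2$. By interpolation and the claim, $\|\varphi\|_{C^2}^2\leq C\|\varphi\|_{L^2}^{3/2}$ with $\|\varphi\|_{L^2}$ as small as we wish. Thus for $F$ near $1$ and large $\varsigma$, \eqref{lin} gives
\[
I_+'\geq I_+-\frac{I_++I_-}{4n},\qquad I_-'\leq-\frac2nI_-+\frac{I_++I_-}{4n}.
\]
Hence $(I_+-I_-)'\geq\frac12(I_+-I_-)$. Since $I_+-I_-$ is bounded, it is nonpositive. Then $I_-'\leq-I_-/n$, and $\|\varphi\|_{L^2}$ decays exponentially. Interpolation with \eqref{deriv} gives exponential decay in every $C^m$.\qed

\section{Instability of the Wulff shape}\label{sec8}

For a symmetric anisotropy $F$, let $\lambda_*$ be the first nonzero eigenvalue of $-\mathcal L$ on symmetric functions. In view of \eqref{lin}, the critical value is $2n$. The next lemma is the analogue for the cylinder of a computation for the cube in \cite{KM22}.

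\begin{lem}\label{lem-eig}
For $n\geq2$ there is a symmetric anisotropy with $\lambda_*<2n$.
\end{lem}
\begin{proof}
Let $I=[-e_{n+1},e_{n+1}]$, and let $\mathcal C$ be the sum of $I$ and the unit ball of $\R^n$. Approximate $\mathcal C$ by $W_F$ and $I$ by a body with support function $g$, where $F$ is a symmetric anisotropy and $g$ is smooth and symmetric. Put $\varphi=g/F-c$, where $c=\V(g,W_F,\dots,W_F)/|W_F|$. Then $\int\varphi\,d\mu_F=0$. Mixed volumes are continuous, surface area measures are weakly continuous, and a mixed volume containing $I$ twice vanishes. So in the limit
\[
c\to\frac1{n+1},\qquad\int\varphi^2d\mu_F\to\frac{n|\mathcal C|}{n+1},\qquad
\V(\varphi F,\varphi F,W_F,\dots,W_F)\to-\frac{|\mathcal C|}{(n+1)^2}.
\]
By \eqref{mixed}, the Rayleigh quotient of $\varphi$ for $-\mathcal L$ tends to $n+1$, which is less than $2n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
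Take $F$ as in Lemma \ref{lem-eig}. The solution stays symmetric. With primes denoting $\vartheta$-derivatives, the eigenvalues of $\tau[s]$ are
\[
\tau_1=s+\frac{Fs''+2F's'}{F+F''},\qquad\tau_2=\dots=\tau_n=s+\gamma s',\qquad\gamma=\frac{F\cot\vartheta}{F+F'\cot\vartheta}.
\]
Differentiating \eqref{gauss}, we see that $s'$ solves a linear homogeneous parabolic equation on $(0,\pi/2)$ and vanishes at both ends. On compact time intervals the coefficient of order zero is bounded above, since its only unbounded part is $(n-1)\gamma'/\tau_2^2$ and $\gamma'\to-\infty$ as $\vartheta\to0$. By the maximum principle, $s(\cdot,t)$ stays monotone and nonconstant.

By Sturm--Liouville theory, an eigenfunction $\psi$ for $\lambda_*$ has exactly one zero $\vartheta_0$ in $[0,\pi/2]$, and this zero is interior and simple. Put $\bar s(t)=s(\vartheta_0,t)$ and $\varphi=s/\bar s-1$. Choosing the sign of $\psi$ suitably, we have
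\[
A(t):=\int\varphi\psi\,d\mu_F=\int|\varphi||\psi|\,d\mu_F>0 .
\]

Suppose that some rescaling of $M_t$ converges to $\Sigma_F$ in the Hausdorff distance. By symmetry $\varphi\to0$ uniformly. Comparison with balls and Lemma \ref{lem-int} show that the hypersurfaces $M_t/\bar s$ converge smoothly, so $\varphi\to0$ in $C^\infty$ and $A\to0$. As the zero of $\psi$ is simple, $\|\varphi\|_{L^1}^2\leq CA\|\varphi\|_{C^0}$. By interpolation, $\|\varphi\|_{C^2}\leq C_\eta\|\varphi\|_{L^1}^{1-\eta}$ for every $\eta\in(0,1)$. Combining these gives $\|\varphi\|^2_{C^2}=o(A)$. Now \eqref{gauss} reads
\[
\bar s\,s_t=-n+\mathcal L\varphi+n\varphi+O(\|\varphi\|_{C^2}^2).
\]
In particular $\bar s\,\bar s_t=-n+o(1)$. Since $\bar sA=\int s\psi\,d\mu_F$ and $\int\psi\,d\mu_F=0$, we obtain
\[
\bar s^2\,\frac{dA}{dt}=\big(2n-\lambda_*+o(1)\big)A>0
\]
for $t$ close to $T$. This contradicts $0<A\to0$.
\end{proof}

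\end{document}
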